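\documentclass[12pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\T}{{\mathsf T}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\bf Explicit subspaces of $\ell_1^N$ with distortion $O(\sqrt{\log\log N})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $\eta>0$, we construct in deterministic polynomial time a subspace $X\subseteq\R^N$ of dimension at least $(1-\eta)N$ on which
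$$
\Omega\left(\frac1{\sqrt{\log\log N}}\right)\sqrt N\,\|x\|_2\le\|x\|_1\le\sqrt N\,\|x\|_2 .
$$
The best earlier deterministic construction of proportional dimension, due to Guruswami, Lee and Razborov, has distortion $(\log N)^{O(\log\log\log N)}$. A second, simpler construction has distortion $\sqrt{N/k}\,(\log N)^{O(1)}$ in every codimension $k\le N/2$. This is optimal up to the polylogarithmic factor, and it yields explicit matrices with $s(\log N)^{O(1)}$ rows from which basis pursuit stably recovers all $s$-sparse signals.

\smallskip
Both subspaces are cut out by local constraints, with one family of constraints for each scale of sparsity. The gain comes from analyzing each scale on its own, so that the losses at different scales are not multiplied together.
\end{abstract}

\section{Introduction}

By theorems of Figiel, Lindenstrauss and Milman \cite{FLM77} and of Kashin \cite{Kas77}, $\R^N$ has subspaces of dimension proportional to $N$ on which $\|x\|_1$ and $\sqrt N\|x\|_2$ agree up to a constant factor. Kashin's theorem allows dimension $(1-\eta)N$ for any fixed $\eta>0$. The proofs choose the subspace at random.

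Such subspaces are the real counterparts of good error-correcting codes, and they are the null spaces that one wants in compressed sensing \cite{KT07}. Producing one deterministically is a long-standing problem, recently recorded as still open in \cite{Bha26}. We do not reach a constant factor here, but we come within $O(\sqrt{\log\log N})$ of it.

\subsection{Previous results and our contributions}

The {\em distortion} of a subspace $X\subseteq\R^N$ is
$$
\Delta(X)=\max_{0\ne x\in X}\frac{\sqrt N\,\|x\|_2}{\|x\|_1}.
$$
We call $X$ {\em explicit} if a deterministic algorithm outputs, in time $N^{O(1)}$, a matrix with entries in $\{0,1,-1\}$ whose kernel is $X$.

Constant distortion has been achieved deterministically in sublinear dimension. Rudin's work \cite{Rud60} gives dimension $\Omega(\sqrt N)$, and Indyk \cite{Ind07} reached dimension $N/2^{(\log\log N)^{O(1)}}$ with distortion $1+o(1)$. In proportional dimension, the number of random bits needed for constant distortion was lowered to $O(N\log N)$ by Artstein-Avidan and Milman \cite{AM06} and to $O(N)$ by Lovett and Sodin \cite{LS08}. Guruswami, Lee and Wigderson \cite{GLW08}, and then Indyk and Szarek \cite{IS10}, used $N^\gamma$ bits for any fixed $\gamma>0$.

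With no randomness at all, Guruswami, Lee and Razborov \cite[Theorem 1.1]{GLR10} obtained
$$
\dim(X)\ge(1-\eta)N,\qquad \Delta(X)\le(\eta^{-1}\log\log N)^{O(\log\log N)} .
$$
To our knowledge this has remained the best deterministic bound in proportional dimension; see the account in \cite{GMM22}. Our main theorem replaces the exponent $O(\log\log N)$ by a constant.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $N\ge4$ and $0<\eta\le1/2$, there is an explicit subspace $X\subseteq\R^N$ with $\dim(X)\ge(1-\eta)N$ and
$$
\Delta(X)\le\eta^{-C}\sqrt{\log\log N}.
$$
\end{theorem}

Letting $\eta$ tend to zero slowly gives dimension $(1-o(1))N$ and distortion $(\log\log N)^{1/2+o(1)}$. The theorem also supersedes \cite[Theorem 1.2]{GLR10}, which spends $N^{1/\log\log N}$ random bits to get distortion $(\log N)^{O(1)}$.

When $\eta$ is small, a different construction does better.

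\begin{theorem}\label{thm:width}
There is an absolute constant $C$ such that for all $N\ge4$ and $0<\eta\le1/2$, there is an explicit subspace $X\subseteq\R^N$ with $\dim(X)\ge(1-\eta)N$ and
$$
\Delta(X)\le\eta^{-1/2}(\log N)^C .
$$
\end{theorem}

For $1/N\le\eta\le1/2$, every subspace of this dimension has distortion $\Omega(\eta^{-1/2})$ \cite{GG84}. So Theorem \ref{thm:width} is optimal up to the polylogarithmic factor throughout this range.

\subsection{Proof techniques}

\subsubsection{Treating the scales separately}

We keep the framework of \cite{GLR10}, which comes from the codes of Tanner \cite{Tan81} and of Sipser and Spielman \cite{SS96}. A bipartite graph groups the coordinates into overlapping blocks, and each block is required to lie in the kernel of an inner matrix. The analysis in \cite{GLR10} moves through about $\log\log N$ scales. At each scale it shows that some fraction of the mass outside the $t_j$ largest coordinates also lies outside the $t_{j+1}$ largest. The final bound is governed by the product of these fractions.

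The proof of Theorem \ref{thm:width} shows in the simplest way how to avoid such a product. In the kernel of an incoherent matrix with $k$ rows, one coordinate of size $1$ forces an $\ell_1$ norm of about $\sqrt k$. If the $K$ largest coordinates of $x$ meet about $K$ different blocks, these contributions add up, and the $K$-th largest coordinate is bounded directly in terms of $\|x\|_1$. Dispersers supply suitable blocks. The $\ell_\infty/\ell_1$ property of incoherent matrices is well known (see \cite{NNW14}). Dispersers were combined with superimposed codes in Indyk's selectors \cite{Ind02}, and random hashing at every dyadic scale appears in \cite{GSTV07}.

\subsubsection{The main construction}

The argument just sketched pays for $\log N$ scales and for the degree of the dispersers. Theorem \ref{thm:main} needs a remedy for each.

First, we use inner matrices $B$ with $d$ columns for which the off-diagonal part of $B^\T B$ maps every $d^{1/4}$-sparse vector to a vector of small $\ell_4$ norm. As a result, the contribution of the $d^{1/4}$ largest coordinates of a block cannot be canceled by other coordinates, even if there are $d/(\log N)^{O(1)}$ of them. One block size then serves all ranks from about $N/d^{0.9}$ to $N/d^{0.8}$, and $O(\log\log N)$ block sizes suffice. Fourth moments have been used for Euclidean sections since \cite{Rud60}; here they are applied to the Gram matrix of the constraints.

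Second, our blocks come from extractors, as in \cite{Ind07}, so each coordinate lies in polylogarithmically many of them. Growing degree is identified in \cite[Section 5]{GLR10} as the obstacle to using graphs of this kind. In our analysis, the degree affects the mass bound only through the operator norm of the full constraint matrix. We bring that norm down to $2$ by choosing signs and columns with the barrier method of Batson, Spielman and Srivastava \cite{BSS12}.

\subsubsection{The last scales}

These two steps give a subspace in which every vector keeps an $\Omega(\sqrt{\eta/\log\log N})$ fraction of its norm after any $N/(\log N)^{O(1)}$ coordinates are deleted. To pass from there to a constant fraction of the coordinates, we use the construction of \cite{GLW08}. For so short a range, its inner subspace is small enough to be found by exhaustive search.

\subsection{Organization}

Section \ref{sec:prelim} collects the graphs we need and the basic facts about spread subspaces. Section \ref{sec:inner} gives the two inner matrices. Section \ref{sec:global} builds the global subspaces and proves both theorems. Section \ref{sec:discussion} describes what remains open.

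\subsection{Relationship to compressed sensing}

Given $Ax$, basis pursuit returns a vector $v$ of least $\ell_1$ norm with $Av=Ax$. Kashin and Temlyakov \cite{KT07} showed that if $1\le s\le N/(16\Delta(\ker A)^2)$, then for every $x\in\R^N$,
\begin{equation}\label{eq:cs}
\|x-v\|_2\le\frac1{\sqrt s}\min_{|\supp(z)|\le s}\|x-z\|_1 .
\end{equation}
Theorem \ref{thm:width} therefore gives, for every $s$, an explicit matrix with $s(\log N)^{O(1)}$ rows that satisfies \eqref{eq:cs}. For comparison, the expander-based matrices of \cite{BGIKS08} have $s\,2^{(\log\log N)^{O(1)}}$ rows and bound the error in $\ell_1$. The usual route to \eqref{eq:cs} is the restricted isometry property, for which the recent explicit construction of K\"ummerle and Mixon \cite{KM26} has $s^{3/2+o(1)}$ rows. We do not claim that our matrices have that property.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

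Logarithms are to base $2$, and $[N]=\{1,\dots,N\}$. Implied constants are absolute. For a matrix $A$, $\|A\|$ is its Euclidean operator norm. For $x\in\R^N$ and $S\subseteq[N]$, we write $\bar S=[N]\setminus S$, and $x_S$ is the restriction of $x$ to $S$, extended by zeros when convenient. The numbers $|x_i|$, sorted in non-increasing order, are $x_1^*\ge\dots\ge x_N^*$. For real $t\ge0$ we put
$$
\tau_t(x)=\min_{|S|\le t}\|x_{\bar S}\|_2=\Big(\sum_{i>t}(x_i^*)^2\Big)^{1/2}.
$$
Both theorems hold with $X=\R^N$ when $\eta<1/N$. After rounding $\eta$ down, we may thus assume that it is a power of $1/2$ with $O(\log N)$ bits.

\subsection{Expanders, dispersers and samplers}

\subsubsection{Spectral expanders}

Graphs may have loops and multiple edges. For a regular undirected graph $G$, let $\lambda(G)$ be the norm of its random walk matrix on the vectors with coordinate sum zero.

\begin{theorem}[\cite{GG81}; see {\cite[Section 8]{HLW06}}]\label{thm:expander}
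There is an integer constant $w\ge1$ such that for every integer $n\ge0$ one can construct, in time $2^{O(n)}$, a $2^w$-regular graph $G$ on $2^n$ vertices with $\lambda(G)\le2^{-9}$.
\end{theorem}

The cited graphs are $8$-regular, have $\lambda\le5\sqrt2/8$, and exist on any square number of vertices. To get the form above, double every edge if $n$ is even, and take the tensor product with the complete graph with loops on two vertices if $n$ is odd. Then take a fixed power.

\subsubsection{Dispersers}

The following result of Ta-Shma, Umans and Zuckerman is used for Theorem \ref{thm:width}. It is their disperser with seed length $O(\log n)$ and entropy loss $O(\log n)$.

\begin{theorem}[\cite{TUZ07}]\label{thm:disperser}
There is a constant $C_0$ with the following property. For every $n\ge2$ and every power of two $K\le2^n$, one can construct in time $2^{O(n)}$ a bipartite graph with $2^n$ left vertices, left degree at most $n^{C_0}$, and $M\ge K/n^{C_0}$ right vertices, in which any $K$ left vertices have at least $M/2$ neighbors.
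\end{theorem}

\subsubsection{Samplers}

For Theorem \ref{thm:main} we need graphs in which, for any small set of blocks, very few coordinates have most of their blocks in that set.

\begin{defn}
A map $h:V\times[D]\to U$ is a {\em $(\beta,\alpha,\gamma)$-sampler} if for every $W\subseteq U$ with $|W|\le\beta|U|$, at most $\gamma|V|$ elements $i\in V$ satisfy $\Pr_{\omega\in[D]}[h(i,\omega)\in W]>\alpha$.
\end{defn}

Recall that $E:\{0,1\}^b\times[D]\to\{0,1\}^{b'}$ is a {\em $(k,\eps)$-extractor} if $E(Z,\omega)$ is within total variation distance $\eps$ of uniform whenever $Z$ has min-entropy at least $k$ and the seed $\omega$ is uniform and independent of $Z$.

\begin{theorem}[\cite{GUV09}]\label{thm:extractor}
For every constant $\xi>0$ and all integers $1\le k\le b$, there is a $(k,1/8)$-extractor on $\{0,1\}^b$, computable in time polynomial in $b$, with a seed of $O_\xi(\log (2b))$ bits and an output of at least $(1-\xi)k$ bits.
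\end{theorem}

We need blocks of size about $2^m$ with failure probability close to $2^{-m}$, even when $m$ is much smaller than $n$. Samplers with parameters of this kind are known from \cite{Zuc97,RVW00}. For completeness we derive the exact statement we use, by composing Theorem \ref{thm:extractor} with expander walks \cite{AKS87}.

\begin{prop}\label{prop:sampler}
For every $n\ge80$ there is an integer $D=D(n)\le n^{O(1)}$ such that for each integer $m$ with $80\le m\le n$, one can construct in time $2^{O(n)}$ a $(2^{-12},\,3/4,\,2^{-0.9m})$-sampler $h:[2^n]\times[D]\to[2^{n-m}]$.
\end{prop}

\begin{proof}
Let $w$ be as in Theorem \ref{thm:expander}, and first let $b$ be any integer with $m\le b\le2wm$. Apply Theorem \ref{thm:extractor} with $k=b-\lfloor0.95m\rfloor$ and $\xi=1/(40w)$. Since $(1-\xi)k\ge k-\xi b\ge b-m$, truncating the output gives a $(k,1/8)$-extractor
$$
E:\{0,1\}^b\times[D']\to\{0,1\}^{b-m},
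$$
where $D'\le b^{O(1)}$ is a power of two. This map is a $(1/8,\,1/4,\,2^{1-0.95m})$-sampler. Indeed, if $2^k$ inputs each hit a set of density at most $1/8$ with probability above $1/4$, the uniform distribution on them would violate the extractor property. If $n\le2wm$, we take $b=n$ and $h=E$.

Suppose now that $n>2wm$. Let $\ell$ be the power of two in $[m,2m)$, put $b=w\ell$, and let $G$ be the graph of Theorem \ref{thm:expander} on $2^{n-b}$ vertices. It has exactly $2^n$ walks of $\ell$ steps, which we identify with $[2^n]$. Write $v_j(i)$ for the position of walk $i$ after $j$ steps. For each $j\in[\ell]$ and each vertex $v$, exactly $2^b$ walks have $v_j(i)=v$. Number them by $\{0,1\}^b$, and let $\pi_j(i)$ be the number given to $i$. Define
$$
h(i,(j,\omega))=\big(v_j(i),\,E(\pi_j(i),\omega)\big),\qquad j\in[\ell],\ \omega\in[D'].
$$
The codomain has $2^{n-m}$ elements.

Let $W$ be a subset of the codomain of density at most $2^{-12}$. Let $W'$ be the set of vertices $v$ for which $\{u:(v,u)\in W\}$ has density above $1/8$. Then $W'$ has density at most $2^{-9}$. Say that $(i,j)$ is of type I if $v_j(i)\in W'$. Say that it is of type II if $v_j(i)\notin W'$ and $\Pr_\omega[h(i,(j,\omega))\in W]>1/4$.

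Let $P$ be the random walk matrix of $G$ and $\Pi$ the coordinate projection onto $W'$. Splitting off the constant eigenvector shows that $\|\Pi P^p\Pi\|\le2^{-9}+\lambda(G)\le2^{-8}$ for all $p\ge1$. Hence a random walk is in $W'$ at each of $\ell/4$ prescribed times with probability at most $2^{-2\ell}$. By a union bound, the fraction of $i$ that have more than $\ell/4$ pairs of type I is at most $2^{-\ell}\le2^{-m}$.

For each $j$, the fraction of $i$ for which $(i,j)$ is of type II is at most $2^{1-0.95m}$. By Markov's inequality, the fraction of $i$ that have more than $\ell/4$ pairs of type II is at most $2^{3-0.95m}$.

Every remaining $i$ is mapped into $W$ with probability at most $\frac14+\frac14+\frac14$, and $2^{-m}+2^{3-0.95m}\le2^{-0.9m}$ for $m\ge80$. In both cases the number of seeds is a power of two bounded by $n^{O(1)}$. Repeating seeds makes it the same for all $m$.
\end{proof}

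\subsection{Distortion and spreading}

We use the following notions from \cite{GLR10}.

\begin{defn}
A subspace $X\subseteq\R^N$ is {\em $(t,\eps)$-spread} if $\tau_t(x)\ge\eps\|x\|_2$ for all $x\in X$. It is {\em $(t,T,\eps)$-spread} if $\tau_T(x)\ge\eps\,\tau_t(x)$ for all $x\in X$.
\end{defn}

The next lemma is a variant of \cite[Lemma 2.11]{GLR10}. Part (a) has $\eps^{-1}$ in place of the $\eps^{-2}$ there.

\begin{lemma}\label{lem:spread}
Let $X\subseteq\R^N$ be a non-zero subspace.
\begin{enumerate}
\item[(a)] If $X$ is $(t,\eps)$-spread with $t,\eps>0$, then $\Delta(X)\le\eps^{-1}\sqrt{N/t}$.
\item[(b)] If $\Delta(X)\le K$, then $X$ is $\big(\frac N{4K^2},\frac1{2K}\big)$-spread.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $i>t$ we have $x_i^*\le\|x\|_1/t$. Hence $\eps^2\|x\|_2^2\le\tau_t(x)^2\le\|x\|_1^2/t$.

(b) Let $x\in X$ be a unit vector and $|S|\le N/(4K^2)$. Then $\|x\|_1\ge\sqrt N/K$ and $\|x_S\|_1\le\sqrt N/(2K)$. So $\sqrt N\|x_{\bar S}\|_2\ge\|x_{\bar S}\|_1\ge\sqrt N/(2K)$.
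\end{proof}

We will apply the probabilistic existence theorem only in dimension $O(\sqrt{\log N})$.

\begin{theorem}[\cite{Kas77,GG84}; see {\cite[Theorem 2.12]{GLR10}}]\label{thm:kashin}
For $1\le k\le d/2$, there is a $k\times d$ matrix with entries $\pm1$ whose kernel has distortion $O\big(\sqrt{(d/k)\log(d/k)}\big)$.
\end{theorem}

\section{Two explicit inner matrices}\label{sec:inner}

The inner matrix for Theorem \ref{thm:width} is the Reed--Solomon incidence matrix of Kautz and Singleton \cite{KS64} and DeVore \cite{DeV07}.

\begin{prop}\label{prop:RS}
Let $n\ge1$ and $1\le d\le2^n$ be integers, and let $k>0$ be real. In time polynomial in $n$, $d$ and $k$, one can construct a $0/1$ matrix with $d$ columns and at most $k$ rows such that every $z$ in its kernel satisfies
$$
\|z\|_1\ge\frac{\sqrt k}{2n}\|z\|_\infty .
$$
\end{prop}

\begin{proof}
If $k<4$, the inequality holds on all of $\R^d$ and no rows are needed. Otherwise let $p\ge2$ be the power of two with $\sqrt k/2<p\le\sqrt k$. Choose $d$ distinct polynomials of degree less than $n$ over $\F_p$, and take as columns the indicator vectors of their graphs in $\F_p^2$. Each column has $p$ ones, and any two columns share at most $n$ ones. If $z$ is in the kernel, taking the inner product with column $i$ gives $p|z_i|\le n\|z\|_1$.
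\end{proof}

The inner matrix for Theorem \ref{thm:main} consists of the rows of a Hadamard matrix indexed by a multiplicative subgroup. We use two classical facts about a multiplicative character $\chi$ of $\F_d$ of order $\nu>1$, extended by $\chi(0)=0$ \cite[Theorems 5.11 and 5.41]{LN97}. First, its Gauss sum with a non-trivial additive character has modulus $\sqrt d$. Second (Weil's bound), if a monic polynomial $f$ is not a $\nu$-th power and has at most four distinct roots in its splitting field, then $|\sum_{u\in\F_d}\chi(f(u))|\le3\sqrt d$. The moment computation below follows the method of Davenport and Erd\H os \cite{DE52}.

\begin{prop}\label{prop:inner}
Let $a\ge2$ be even, let $m$ be a positive multiple of $a$, and put $q=2^a-1$ and $d=2^m$. In time $d^{O(1)}$ one can construct a matrix $B$ with $d$ columns, at most $d/q$ rows, entries $\pm2^{-m/2}$ and $\|B\|=1$, with the following property. If $z\in\R^d$ has at most $\theta d$ non-zero entries and $|S|\le d^{1/4}$, then
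\begin{equation}\label{eq:inner}
\|Bz\|_2^2\ge\frac1{2q}\|z_S\|_2^2-4\theta^{1/4}\|z\|_2^2 .
\end{equation}
\end{prop}

\begin{proof}
Since $a$ divides $m$, the group $\F_d^*$ has a subgroup $H$ of index $q$. Let $\psi(u)=(-1)^{\mathrm{Tr}(u)}$, where $\mathrm{Tr}$ is the trace from $\F_d$ to $\F_2$, and set
$$
B_{e,u}=\frac{\psi(eu)}{\sqrt d},\qquad e\in H,\ u\in\F_d .
$$
The rows are orthonormal. Write $B^\T B=\kappa I+R$, where $\kappa=|H|/d\ge1/(2q)$ and $R$ has zero diagonal.

Let $\chi$ range over the $q$ characters of $\F_d^*$ that are trivial on $H$, with $\chi(0)=0$ for all of them. Put $g_\chi=\sum_{e\ne0}\bar\chi(e)\psi(e)$. The indicator function of $H$ is $\frac1q\sum_\chi\bar\chi$, and therefore
$$
R_{u,v}=\frac1{qd}\sum_\chi g_\chi\,\chi(u+v).
$$
(For $u=v$ both sides vanish, as the characteristic is two.) Let $y=z_S$, extended by zeros, and put $f_\chi(u)=\sum_v\chi(u+v)y_v$. Then $Ry=\frac1{qd}\sum_\chi g_\chi f_\chi$. Note that $\|y\|_1\le d^{1/8}\|y\|_2$.

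If $\chi$ has order $\nu>1$, then
$$
\|f_\chi\|_4^4=\sum_{v_1,\dots,v_4}y_{v_1}y_{v_2}y_{v_3}y_{v_4}\sum_u\chi\big((u+v_1)(u+v_2)(u+v_3)^{\nu-1}(u+v_4)^{\nu-1}\big).
$$
When some value occurs exactly once among $v_1,\dots,v_4$, the polynomial is not a $\nu$-th power and Weil's bound applies. Every other quadruple splits into two pairs of equal values in one of three ways, and for these we bound the inner sum by $d$. Thus
$$
\|f_\chi\|_4^4\le3\sqrt d\,\|y\|_1^4+3d\,\|y\|_2^4\le6d\,\|y\|_2^4 ,
$$
and $\|g_\chi f_\chi\|_4\le2d^{3/4}\|y\|_2$. The last bound also holds for the trivial character, for which $g_\chi=-1$ and $\|f_\chi\|_\infty\le\|y\|_1$. Summing over $\chi$ gives
\begin{equation}\label{eq:four}
\|Ry\|_4\le2d^{-1/4}\|y\|_2 .
\end{equation}

Since $\|B(z-y)\|_2^2\ge0$ and $\langle y,z\rangle=\|y\|_2^2$, we have
$$
\|Bz\|_2^2\ge\langle B^\T By,\,2z-y\rangle=\kappa\|y\|_2^2+\langle Ry,\,2z-y\rangle .
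$$
The vector $2z-y$ has at most $\theta d$ non-zero entries and Euclidean norm at most $2\|z\|_2$. By H\"older's inequality and \eqref{eq:four},
$$
|\langle Ry,\,2z-y\rangle|\le\|Ry\|_4\cdot(\theta d)^{1/4}\cdot2\|z\|_2\le4\theta^{1/4}\|z\|_2^2 . \qedhere
$$
\end{proof}

The right-hand side of \eqref{eq:inner} depends only on the absolute values of the entries of $z$. We are therefore free to change the signs of columns, independently in each copy of $B$ that we use.

\section{From local constraints to global spreading}\label{sec:global}

\subsection{Stacking matrices with bounded norm}

Stacking $p$ matrices of norm $1$ can produce a matrix of norm $\sqrt p$. The next lemma removes this loss by changing signs and discarding columns. The potential function and its update are the upper barrier of \cite{BSS12}.

\begin{lemma}\label{lem:sign}
Let $A_1,\dots,A_p$ be rational matrices of norm at most $1$, each with $N_0\ge2N$ columns, and with $k$ rows in total, where $1\le k\le N$. In deterministic polynomial time one can find diagonal $\pm1$ matrices $\Sigma_1,\dots,\Sigma_p$ and a set $J\subseteq[N_0]$ of size $N$ with the following property. The $k\times N$ matrix $A$ obtained by stacking $A_1\Sigma_1,\dots,A_p\Sigma_p$ and keeping the columns in $J$ has $\|A\|\le2$.
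\end{lemma}

\begin{proof}
Let $\sigma\in\{\pm1\}^p$ consist of the first $p$ entries of a uniformly random row of the Sylvester--Hadamard matrix whose order lies in $[p,2p)$. Then $\E\,\sigma_l\sigma_{l'}=0$ for $l\ne l'$. For $i\in[N_0]$, let $e_i$ be the $i$-th standard basis vector and put $v_{i,\sigma}=(\sigma_1A_1e_i,\dots,\sigma_pA_pe_i)\in\R^k$. Then
\begin{equation}\label{eq:isotropy}
\sum_{i\in[N_0]}\E_\sigma\,v_{i,\sigma}v_{i,\sigma}^\T=A_1A_1^\T\oplus\dots\oplus A_pA_p^\T\preceq I .
\end{equation}

We choose the $N$ columns of $A$ one at a time, each of the form $v_{i,\sigma}$ with a new index $i$. Let $M$ be the sum of $vv^\T$ over the columns chosen so far. We maintain a number $u$ such that
\begin{equation}\label{eq:invariant}
M\prec uI\qquad\text{and}\qquad\Phi_u(M):=\tr\,(uI-M)^{-1}\le N/2 .
\end{equation}
Initially $M=0$ and $u=2$.

For one step, put $u'=u+2/N$, $Q=(u'I-M)^{-1}$ and $\rho=\Phi_u(M)-\Phi_{u'}(M)$. Diagonalizing $M$ shows that $\rho\ge\frac2N\tr Q^2>0$ and $\tr Q\le N/2$. At least $N$ indices are still unused. By \eqref{eq:isotropy}, if $i$ is a uniformly random unused index, then $v=v_{i,\sigma}$ satisfies $\E\,vv^\T\preceq I/N$. Hence
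$$
\E\left[\frac{v^\T Q^2v}\rho+v^\T Qv\right]\le\frac1N\left(\frac{\tr Q^2}\rho+\tr Q\right)\le1 .
$$
By trying all pairs $(i,\sigma)$, we find one for which the quantity in brackets is at most $1$. For this pair $v^\T Qv<1$, so $M+vv^\T\prec u'I$. The Sherman--Morrison formula gives
$$
\Phi_{u'}(M+vv^\T)=\Phi_{u'}(M)+\frac{v^\T Q^2v}{1-v^\T Qv}\le\Phi_{u'}(M)+\rho=\Phi_u(M).
$$
So \eqref{eq:invariant} holds for $M+vv^\T$ and $u'$. We add $i$ to $J$ and set $(\Sigma_l)_{ii}=\sigma_l$ for each $l$.

After $N$ steps we have $u=4$ and $AA^\T=M\prec4I$. The signs outside $J$ are arbitrary. All computations are with rational numbers of polynomial length.
\end{proof}

\subsection{The spreading theorem}

We can now prove the main step toward Theorem \ref{thm:main}.

\begin{theorem}\label{thm:spread}
There is an absolute constant $C_1$ such that for all sufficiently large $N$ and all $\eta$ with $1/\log N\le\eta\le1/2$, there is an explicit subspace $X\subseteq\R^N$ with $\codim(X)\le\eta N$ which is
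$$
\left(\frac N{(\log N)^{C_1}},\ \Omega\left(\sqrt{\frac\eta{\log\log N}}\right)\right)\text{-spread}.
$$
\end{theorem}

\begin{proof}
{\em Parameters.} Let $N_0=2^n$ satisfy $2N\le N_0<4N$. Let $D=D(n)$ be as in Proposition \ref{prop:sampler}, and put $r=\lceil9\log n\rceil$. Let $a$ be the least even integer for which $q=2^a-1$ is at least $8rD/\eta$. Then
\begin{equation}\label{eq:q}
\frac{8rD}\eta\le q\le\frac{35rD}\eta,\qquad8\le a\le O(\log n).
\end{equation}
Put
$$
t=2^{-80a}N_0,\qquad\theta=2^{-16a}.
$$
Then $t\ge N/(\log N)^{C_1}$ for an absolute constant $C_1$, and $\theta^{1/4}\le q^{-4}$.

Let $\mu_1=\lfloor n/a\rfloor$, which exceeds $100$ for large $N$. Define $\mu_{j+1}=\lceil8\mu_j/9\rceil$, stopping at the first index $s$ with $\mu_s\le100$. For $j<s$ we have $89\le\mu_{j+1}\le0.9\mu_j$, so $s+1\le2+7\log n\le r$. The block sizes will be $d_j=2^{a\mu_j}$ for $1\le j\le s$, and $d_0=d_1$. To these we attach intervals of ranks
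$$
I_0=\big(0,\ d_0^{1/4}\big],\qquad I_j=\big(N_0d_j^{-0.9},\ N_0d_j^{-0.8}\big]\quad(1\le j\le s).
$$
These intervals cover $(0,t]$. Indeed, $N_0<2^ad_1$ gives $N_0d_1^{-0.9}\le d_1^{1/4}$, so there is no gap between $I_0$ and $I_1$. For $j\ge1$ there is none between $I_j$ and $I_{j+1}$, because $0.9\mu_{j+1}\ge0.8\mu_j$. Finally, $\mu_s\le100$ gives $N_0d_s^{-0.8}\ge t$.

\medskip\noindent
{\em Construction.} For $0\le j\le s$ and $\omega\in[D]$, we define a partition $\mathcal P_{j,\omega}$ of $[N_0]$ into at most $2N_0/d_j$ blocks of size at most $d_j$. For $j=0$ and every $\omega$, use the partition into consecutive intervals of length $d_0$. For $j\ge1$, let $h_j:[N_0]\times[D]\to[N_0/d_j]$ be the sampler of Proposition \ref{prop:sampler} with $m=a\mu_j$. Cut each fiber $F$ of $h_j(\cdot,\omega)$ into $\lceil|F|/d_j\rceil$ blocks of size at most $d_j$.

Let $B_j$ be the matrix of Proposition \ref{prop:inner} with parameters $q$ and $d_j$. Let $A_{j,\omega}$ be the matrix that restricts a vector to each block of $\mathcal P_{j,\omega}$, pads the restriction with zeros to length $d_j$, and applies $B_j$. Since the blocks are disjoint, $\|A_{j,\omega}\|\le1$. Each $A_{j,\omega}$ has at most $2N_0/q$ rows. By \eqref{eq:q}, together they have at most $2rDN_0/q\le\eta N$ rows.

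Apply Lemma \ref{lem:sign} to all the $A_{j,\omega}$. This gives signs $\Sigma_{j,\omega}$, a set $J$ of $N$ columns, and a matrix $A$ with $\|A\|\le2$. We identify $\R^N$ with the vectors in $\R^{N_0}$ supported on $J$, and set $X=\ker(A)$. Every row of $A$ is a multiple of a $\{0,1,-1\}$ vector, so $X$ is explicit, and $\codim(X)\le\eta N$.

\medskip\noindent
{\em A single scale.} Let $z\in\R^{N_0}$ have support $Z$, with $|Z|\le t$. We claim that for $0\le j\le s$,
\begin{equation}\label{eq:scale}
\sum_{\omega\in[D]}\|A_{j,\omega}\Sigma_{j,\omega}z\|_2^2\ \ge\ \frac D{8q}\sum_{i\in I_j}(z_i^*)^2-\frac{4D}{q^4}\|z\|_2^2 .
\end{equation}

For $j=0$, let $S$ index the $\lfloor d_0^{1/4}\rfloor$ entries of $z$ of largest absolute value. Each block contains at most $d_0^{1/4}$ elements of $S$, and at most $t\le2^{-79a}d_0\le\theta d_0$ elements of $Z$. Summing \eqref{eq:inner} over the blocks and over $\omega$ gives \eqref{eq:scale}.

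For $j\ge1$, write $d=d_j$ and $h=h_j$. Let $S$ index the $\lfloor N_0d^{-0.8}\rfloor$ entries of $z$ of largest absolute value. Let $W$ be the set of those $u\in[N_0/d]$ that have, under $h$, more than $d^{1/4}$ preimages in $S\times[D]$ or more than $\theta d$ preimages in $Z\times[D]$. Using $D\le2^a$ and $d\ge2^{89a}$, we get
$$
\frac{|W|}{N_0/d}\le\frac d{N_0}\left(\frac{D|S|}{d^{1/4}}+\frac{Dt}{\theta d}\right)\le Dd^{-0.05}+D\,2^{-64a}\le2^{1-3a}\le2^{-12}.
$$

Fix $\omega$. A block of $\mathcal P_{j,\omega}$ that lies in the fiber of some $u\notin W$ contains at most $d^{1/4}$ elements of $S$ and at most $\theta d$ elements of $Z$. We apply \eqref{eq:inner} to these blocks, and bound the contribution of the other blocks below by zero. Since the blocks are disjoint, this gives
\begin{equation}\label{eq:seed}
\|A_{j,\omega}\Sigma_{j,\omega}z\|_2^2\ge\frac1{2q}\sum_{i\in S:\ h(i,\omega)\notin W}z_i^2-\frac4{q^4}\|z\|_2^2 .
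\end{equation}
By the sampler property, all but at most $N_0d^{-0.9}$ indices $i$ have $h(i,\omega)\notin W$ for at least $D/4$ seeds $\omega$. After the exceptional indices are removed from $S$, the sum of $z_i^2$ over what remains is at least $\sum_{i\in I_j}(z_i^*)^2$. Summing \eqref{eq:seed} over $\omega$ now proves \eqref{eq:scale}.

\medskip\noindent
{\em All scales together.} Let $z\in\R^N$ have at most $t$ non-zero entries. We sum \eqref{eq:scale} over $j$. As the intervals $I_j$ cover $(0,t]$ and $q^3\ge64r$, we obtain
$$
\|Az\|_2^2\ge\left(\frac D{8q}-\frac{4rD}{q^4}\right)\|z\|_2^2\ge\frac D{16q}\|z\|_2^2\ge\gamma^2\|z\|_2^2,\qquad\text{where }\gamma=\sqrt{\frac\eta{560\,r}} .
$$
The last step uses \eqref{eq:q}. Now let $x\in X$, and let $S$ be any set of at most $t$ coordinates. Since $Ax_S=-Ax_{\bar S}$,
$$
\gamma\|x_S\|_2\le\|Ax_S\|_2=\|Ax_{\bar S}\|_2\le2\|x_{\bar S}\|_2 .
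$$
Therefore $\|x\|_2\le(3/\gamma)\|x_{\bar S}\|_2$, and $X$ is $(t,\gamma/3)$-spread. Since $r=O(\log\log N)$, the theorem follows.
\end{proof}

\subsection{Handling large sets with spectral expanders}

It remains to bridge a polylogarithmic gap in the size of the deleted set. The construction and its analysis follow \cite{GLW08}, with exhaustive search in place of the random choice of the inner subspace.

\begin{theorem}\label{thm:large}
Let $C_1$ be as in Theorem \ref{thm:spread}. There are absolute constants $0<c\le1/4$ and $C_2$ such that for all sufficiently large $N$ and all $\eta$ with $(\log N)^{-c}\le\eta\le1/2$, there is an explicit subspace $Y\subseteq\R^N$ with $\codim(Y)\le\eta N$ which is $\big(N/(\log N)^{C_1},\ \eta^{C_2}N,\ \eta^{C_2}\big)$-spread.
\end{theorem}

\begin{proof}
Again let $N_0=2^n$ satisfy $2N\le N_0<4N$. Let $p$ be the largest integer with $d:=2^{wp}\le\sqrt n$. Take the $p$-th power of the graph of Theorem \ref{thm:expander} on $N_0/d$ vertices, and let $P$ be its random walk matrix. This graph is $d$-regular. On vectors with sum zero, $P$ has norm at most $\lambda:=d^{-9/w}$, and $\lambda\le n^{-4/w}$ for large $N$. The bipartite double cover of the graph has $N_0/d$ vertices on each side and $N_0$ edges, which we identify with $[N_0]$. Write $E(v)$ and $E(W)$ for the sets of edges at a vertex $v$ and at a set of vertices $W$.

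Put $k=\lfloor\eta d/8\rfloor$. Since $c\le1/4$, we have $k\ge\eta d/16$ for large $N$. By Theorem \ref{thm:kashin}, some $k\times d$ sign matrix has a kernel of distortion $O(1/\eta)$. By Lemma \ref{lem:spread}(b), this kernel is $(\delta d,\delta)$-spread with $\delta=\eta^{C_3}$, for an absolute positive integer $C_3$. We fix $c$ small enough that $\lambda\le\delta^2/4$.

A sign matrix with a $(\delta d,\delta)$-spread kernel $L$ can be found in time $N^{O(1)}$. There are at most $2^{d^2}\le N_0$ candidates. For each candidate and each of the at most $2^d$ sets $S$ with $|S|\le\delta d$, we test whether the rational quadratic form $\|z_{\bar S}\|_2^2-\delta^2\|z\|_2^2$ is positive semidefinite on the kernel.

Regard $\R^N$ as the first $N$ coordinates of $\R^{N_0}$, and let
$$
Y=\{x\in\R^N:\ x_{E(v)}\in L\text{ for every vertex }v\text{ of the double cover}\}.
$$
Then $\codim(Y)\le2kN_0/d\le\eta N$.

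Fix $x\in Y$ and a set $S_0$ of at most $\delta^2N_0/2$ edges. For $i\ge0$, let $W_i$ be the set of vertices that meet more than $\delta d$ edges of $S_i$, taken on the left side for even $i$ and on the right side for odd $i$. Put $S_{i+1}=E(W_i)$. Summing over the vertices $v\notin W_i$ on that same side, and using the spreading of $L$, we get
\begin{equation}\label{eq:step}
\|x_{\bar S_{i+1}}\|_2^2=\sum_v\|x_{E(v)}\|_2^2\le\delta^{-2}\sum_v\|x_{E(v)\setminus S_i}\|_2^2\le\delta^{-2}\|x_{\bar S_i}\|_2^2 .
\end{equation}

The set $W_0$ has density at most $\delta/2$ in its side. Suppose that $W_i$ has density at most $\delta/2$. At each vertex of $W_{i+1}$, the vector $P\mathbf 1_{W_i}$ then exceeds its mean by more than $\delta/2$. So $(\delta^2/4)|W_{i+1}|\le\lambda^2|W_i|$, which gives $|W_{i+1}|\le\lambda|W_i|$. By induction, $|S_{i+1}|\le\lambda^iN_0$ for all $i$.

Since $\lambda\le n^{-4/w}$, there is an absolute constant $\ell$ with $|S_\ell|\le N/(\log N)^{C_1}$. By \eqref{eq:step}, $\|x_{\bar S_0}\|_2\ge\delta^\ell\|x_{\bar S_\ell}\|_2$. Thus $Y$ is $(N/(\log N)^{C_1},\,\delta^2N,\,\delta^\ell)$-spread, and we may take $C_2=C_3\max\{2,\ell\}$.
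\end{proof}

\subsection{Putting things together}

We prove Theorem \ref{thm:width} first, because it supplies the case of small $\eta$ in Theorem \ref{thm:main}. It uses only Theorem \ref{thm:disperser} and Proposition \ref{prop:RS}.

\begin{proof}[Proof of Theorem \ref{thm:width}]
Let $n=\lceil\log N\rceil$. For each of the at most $n+1$ values $K=1,2,4,\dots$ with $K\le N$, take the disperser of Theorem \ref{thm:disperser} and keep only the left vertices in $[N]$. Let $M_K$ be the number of its right vertices, and let $\Gamma_K(u)\subseteq[N]$ be the neighborhood of a right vertex $u$. For each non-empty $\Gamma_K(u)$, require $x_{\Gamma_K(u)}$ to lie in the kernel of the matrix of Proposition \ref{prop:RS} with $d=|\Gamma_K(u)|$ and
$$
k=k_K:=\frac{\eta N}{(n+1)M_K}.
$$
These are at most $\eta N$ equations in total. Let $X$ be their solution space.

Fix $x\in X$ and $K$. The $K$ coordinates of largest absolute value have at least $M_K/2$ neighbors $u$, and each of these has $\|x_{\Gamma_K(u)}\|_\infty\ge x_K^*$. Every coordinate belongs to at most $n^{C_0}$ of the sets $\Gamma_K(u)$. Hence
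$$
n^{C_0}\|x\|_1\ge\sum_u\|x_{\Gamma_K(u)}\|_1\ge\frac{M_K}2\cdot\frac{\sqrt{k_K}}{2n}\,x_K^*=\frac1{4n}\sqrt{\frac{\eta NM_K}{n+1}}\;x_K^* .
$$
Since $M_K\ge K/n^{C_0}$, we get $K(x_K^*)^2\le n^{O(1)}\|x\|_1^2/(\eta N)$. Grouping the ranks into the intervals $[K,2K)$ gives
$$
\|x\|_2^2\le\sum_KK(x_K^*)^2\le\frac{n^{O(1)}}{\eta N}\|x\|_1^2 ,
$$
which is the required bound on $\Delta(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For bounded $N$ we can take $X=\R^N$, so assume that $N$ is large. Let $c$ be as in Theorem \ref{thm:large}. If $\eta<2(\log N)^{-c}$, then $\log N\le\eta^{-2/c}$, and Theorem \ref{thm:width} already gives distortion $\eta^{-O(1)}$.

Otherwise, apply Theorems \ref{thm:spread} and \ref{thm:large} with $\eta/2$ in place of $\eta$, and let $X$ be the intersection of the two subspaces. It is explicit, and $\codim(X)\le\eta N$. Put $t=N/(\log N)^{C_1}$ and $\eps=(\eta/2)^{C_2}$. Every $x\in X$ satisfies
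$$
\tau_{\eps N}(x)\ge\eps\,\tau_t(x)\ge\Omega\left(\eps\sqrt{\frac\eta{\log\log N}}\right)\|x\|_2 .
$$
By Lemma \ref{lem:spread}(a),
$$
\Delta(X)\le O\big(\eps^{-3/2}\eta^{-1/2}\sqrt{\log\log N}\big)\le\eta^{-O(1)}\sqrt{\log\log N}. \qedhere
$$
\end{proof}

\section{Discussion}\label{sec:discussion}

In codimension $\eta N$, our two constructions give explicit subspaces of distortion
$$
\min\left\{\eta^{-O(1)}\sqrt{\log\log N},\ \eta^{-1/2}(\log N)^{O(1)}\right\},
$$
while a random subspace achieves $O(\sqrt{\eta^{-1}\log(1/\eta)})$. We close with three remarks on what is missing.

\begin{enumerate}
\item {\bf Constant distortion.} For fixed $\eta$, the factor $\sqrt{\log\log N}$ has a single source. In Theorem \ref{thm:spread}, the $\eta N$ equations are shared among about $\log\log N$ block sizes, and the analysis counts a given coordinate at only a bounded number of them. Changing the constants $1/4$, $0.8$ and $0.9$ changes the number of block sizes only by a constant factor. Constant distortion by this method seems to require one family of equations that serves unboundedly many of these scales.

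\item {\bf The dependence on $\eta$.} We have not optimized the exponent $C$ in Theorem \ref{thm:main}. The mass bound in Theorem \ref{thm:spread} is proportional to $\sqrt\eta$, and the larger power enters with Theorem \ref{thm:large}. A natural next goal is distortion $\sqrt{\eta^{-1}\log\log N}\cdot(\log(2/\eta))^{O(1)}$, which would contain both of our theorems.

\item {\bf Stronger explicitness.} The construction for Theorem \ref{thm:main} takes time polynomial in $N$, but its signs and columns are chosen greedily. We do not know how to compute a given entry of the matrix in time $(\log N)^{O(1)}$.
\end{enumerate}

\begin{thebibliography}{99}
\small

\bibitem{AKS87} M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi. Deterministic simulation in LOGSPACE. In {\em Proc. STOC}, 1987.

\bibitem{AM06} S.~Artstein-Avidan and V.~Milman. Logarithmic reduction of the level of randomness in some probabilistic geometric constructions. {\em J. Funct. Anal.}, 235, 2006.

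\bibitem{BSS12} J.~Batson, D.~Spielman, and N.~Srivastava. Twice-Ramanujan sparsifiers. {\em SIAM J. Comput.}, 41, 2012.

\bibitem{BGIKS08} R.~Berinde, A.~Gilbert, P.~Indyk, H.~Karloff, and M.~Strauss. Combining geometry and combinatorics: a unified approach to sparse signal recovery. In {\em Proc. Allerton Conference}, 2008.

\bibitem{Bha26} V.~Bhattiprolu. Inapproximability of $\ell_1\to\ell_2$ subspace distortion. arXiv:2611.22531, 2026.

\bibitem{DE52} H.~Davenport and P.~Erd\H os. The distribution of quadratic and higher residues. {\em Publ. Math. Debrecen}, 2, 1952.

\bibitem{DeV07} R.~DeVore. Deterministic constructions of compressed sensing matrices. {\em J. Complexity}, 23, 2007.

\bibitem{FLM77} T.~Figiel, J.~Lindenstrauss, and V.~Milman. The dimension of almost spherical sections of convex bodies. {\em Acta Math.}, 139, 1977.

\bibitem{GG81} O.~Gabber and Z.~Galil. Explicit constructions of linear-sized superconcentrators. {\em J. Comput. System Sci.}, 22, 1981.

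\bibitem{GG84} A.~Garnaev and E.~Gluskin. The widths of a Euclidean ball. {\em Dokl. Akad. Nauk SSSR}, 277, 1984.

\bibitem{GSTV07} A.~Gilbert, M.~Strauss, J.~Tropp, and R.~Vershynin. One sketch for all: fast algorithms for compressed sensing. In {\em Proc. STOC}, 2007.

\bibitem{GLR10} V.~Guruswami, J.~R. Lee, and A.~Razborov. Almost Euclidean subspaces of $\ell_1^N$ via expander codes. {\em Combinatorica}, 30, 2010. arXiv:0709.0887.

\bibitem{GLW08} V.~Guruswami, J.~R. Lee, and A.~Wigderson. Euclidean sections of $\ell_1^N$ with sublinear randomness and error-correction over the reals. In {\em Proc. RANDOM}, 2008.

\bibitem{GMM22} V.~Guruswami, P.~Manohar, and J.~Mosheiff. $\ell_p$-spread and restricted isometry properties of sparse random matrices. In {\em Proc. CCC}, 2022. arXiv:2108.13578.

\bibitem{GUV09} V.~Guruswami, C.~Umans, and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. {\em J. ACM}, 56, 2009.

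\bibitem{HLW06} S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their applications. {\em Bull. Amer. Math. Soc.}, 43, 2006.

\bibitem{Ind02} P.~Indyk. Explicit constructions of selectors and related combinatorial structures, with applications. In {\em Proc. SODA}, 2002.

\bibitem{Ind07} P.~Indyk. Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$. In {\em Proc. STOC}, 2007.

\bibitem{IS10} P.~Indyk and S.~Szarek. Almost-Euclidean subspaces of $\ell_1^N$ via tensor products: a simple approach to randomness reduction. In {\em Proc. RANDOM}, 2010. arXiv:1001.0041.

\bibitem{Kas77} B.~Kashin. The widths of certain finite-dimensional sets and classes of smooth functions. {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 41, 1977.

\bibitem{KT07} B.~Kashin and V.~Temlyakov. A remark on compressed sensing. {\em Math. Notes}, 82, 2007.

\bibitem{KS64} W.~Kautz and R.~Singleton. Nonrandom binary superimposed codes. {\em IEEE Trans. Inform. Theory}, 10, 1964.

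\bibitem{KM26} C.~K\"ummerle and D.~G. Mixon. Explicit restricted isometries with $k=m^{2/3-o(1)}$. arXiv:2611.14475, 2026.

\bibitem{LN97} R.~Lidl and H.~Niederreiter. {\em Finite Fields}. Cambridge University Press, second edition, 1997.

\bibitem{LS08} S.~Lovett and S.~Sodin. Almost Euclidean sections of the $N$-dimensional cross-polytope using $O(N)$ random bits. {\em Commun. Contemp. Math.}, 10, 2008.

\bibitem{NNW14} J.~Nelson, H.~Nguyen, and D.~Woodruff. On deterministic sketching and streaming for sparse recovery and norm estimation. {\em Linear Algebra Appl.}, 441, 2014.

\bibitem{RVW00} O.~Reingold, S.~Vadhan, and A.~Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders and extractors. In {\em Proc. FOCS}, 2000.

\bibitem{Rud60} W.~Rudin. Trigonometric series with gaps. {\em J. Math. Mech.}, 9, 1960.

\bibitem{SS96} M.~Sipser and D.~Spielman. Expander codes. {\em IEEE Trans. Inform. Theory}, 42, 1996.

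\bibitem{TUZ07} A.~Ta-Shma, C.~Umans, and D.~Zuckerman. Lossless condensers, unbalanced expanders, and extractors. {\em Combinatorica}, 27, 2007.

\bibitem{Tan81} R.~M. Tanner. A recursive approach to low complexity codes. {\em IEEE Trans. Inform. Theory}, 27, 1981.

\bibitem{Zuc97} D.~Zuckerman. Randomness-optimal oblivious sampling. {\em Random Structures Algorithms}, 11, 1997.

\end{thebibliography}
\end{document}
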